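\documentclass[DIV=13]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[unicode]{hyperref}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\const}{const}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{C}P^{2}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{note}{Note}

\title{Bounded limit cycles of non-generic foliations of $\CP$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
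\maketitle

\begin{abstract}
We prove that a foliation of $\CP$ without algebraic leaves and dicritical points has infinitely many homologically independent limit cycles in a bounded domain, however degenerate its singular points are. If the singular points are elementary and non-dicritical, then algebraic leaves are allowed, and the exceptions are exactly the foliations given by closed rational forms. We also find the exact exceptional set for polynomial vector fields with simple non-dicritical singular points at infinity.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $P$ and $Q$ be coprime polynomials. The complex trajectories of the equation
\begin{equation}\label{vf}
\dot x=P(x,y),\qquad \dot y=Q(x,y)
\end{equation}
form a foliation of $\CC^2$, which is also given by the form $\omega=P\,dy-Q\,dx$. It extends to a foliation $\FF$ of $\CP$ with a finite singular set $\Sing\FF$, and all holomorphic foliations of $\CP$ arise in this way. We write $\mathcal A_n$ for the class of foliations with $\deg P,\deg Q\leqslant n$. Its Zariski open subset $\mathcal A_n'$ is defined by the condition that the homogeneous part of $xQ-yP$ of degree $n+1$ has $n+1$ distinct linear factors. For $\FF\in\mathcal A_n'$, the infinite line is invariant, and the eigenvalue along this line is nonzero at each of its singular points.

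\begin{definition}
A free homotopy class of loops on a leaf is a \emph{limit cycle} if its holonomy is not the identity. The derivative of the holonomy is the \emph{multiplier} of the cycle. Limit cycles are \emph{homologically independent} if those of them that share a leaf $L$ have linearly independent classes in $H_1(L)$.
\end{definition}

Yu.~Ilyashenko \cite{Il78} found infinitely many homologically independent limit cycles for almost every $\FF\in\mathcal A_n$. For $n\geqslant3$, A.~Shcherbakov, E.~Rosales-Gonz\'alez and L.~Ortiz-Bobadilla \cite{SRO98} did the same for an open dense set. N.~Goncharuk and Yu.~Kudryashov strengthened both results as follows.

\begin{theorem*}[\cite{GK15}]
Let $n\geqslant2$. Every foliation from a certain full-measure subset of $\mathcal A_n$, and every foliation outside a certain real-analytic subset, has an infinite sequence of limit cycles $[\gamma_j]$ with the following properties:
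\begin{itemize}
\item[a)] they are homologically independent;
\item[b)] their multipliers tend to zero;
\item[c)] all loops $\gamma_j$ lie in one ball of $\CC^2$;
\item[d)] the loops $\gamma_j$ cut a dense subset on some cross-section.
\end{itemize}
\end{theorem*}

We say that $\FF$ \emph{satisfies} a)--c), or a)--d), if it has an infinite sequence of limit cycles with these properties.

Later the same authors \cite{GK17} obtained a) for any foliation with a complex hyperbolic singular point whose separatrix returns to a neighborhood of this point. Related results provide contracting holonomy. C.~Bonatti, R.~Langevin and R.~Moussu \cite{BLM92}, and B.~Deroin and V.~Kleptsyn \cite{DK07}, deal with minimal sets that have no singular points. V.-A.~Nguy\^en \cite{Ng18}, and B.~Deroin, C.~Dupont and V.~Kleptsyn \cite{DDK25}, allow complex hyperbolic singular points.

Our aim is to remove the hyperbolicity and genericity assumptions, and to find out which foliations are really exceptional.

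\begin{definition}
A singular point is \emph{elementary} if it has a nonzero eigenvalue, and \emph{dicritical} if it has infinitely many separatrices. An \emph{invariant current} is a nonzero closed positive $(1,1)$-current whose product with the local defining forms of $\FF$ is zero. A \emph{Darboux integrating factor} is a product $R=\prod F_j^{a_j}$, possibly empty, of complex powers of polynomials such that $d(R\omega)=0$.
\end{definition}

\begin{maintheorem*}
Let $\FF$ be a foliation of $\CP$ of any degree.
\begin{enumerate}
\item If $\FF$ has no invariant currents, then it satisfies a)--c).
\item If $\FF$ has neither algebraic leaves nor dicritical points, then it satisfies a)--c).
\item Suppose that all singular points are elementary and non-dicritical. If $\FF$ is given by a closed rational $1$-form, then each homologically independent set of its limit cycles is finite. Otherwise $\FF$ satisfies a)--c).
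\item Suppose that $\FF\in\mathcal A_n'$ has no dicritical points on the infinite line. Then $\FF$ satisfies a)--c) if and only if it has no Darboux integrating factor with real exponents. If it has no Darboux integrating factor at all, then it satisfies a)--d).
\end{enumerate}
\end{maintheorem*}

Item~1 puts no restriction on the singular points. Item~2 allows points of any multiplicity, and Item~4 allows arbitrary singular points in $\CC^2$. Item~3 covers all foliations with reduced singularities, including saddle-nodes, real nodes, resonant saddles and non-linearizable irrational saddles.

The key step is Lemma~\ref{minimal}. There we construct a real flow along the leaves that expands their area and is repelled by the singular points. Since the volume of $\CP$ is finite, this flow has to contract in the transversal direction. Its orbits never approach the singular points, so the nature of these points is irrelevant.

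One may expect that every foliation without a singular transversely projective structure satisfies a)--c). We do not prove this. Apart from Items~1 and~4, the theorem says nothing about dicritical foliations, or about those that have both an algebraic leaf and a non-elementary point.

\section{Preliminaries}

\subsection{Singular points}

The facts recalled here can be found in \cite{IYa07,Br15}. A singular point with two nonzero eigenvalues is \emph{complex hyperbolic}, a \emph{saddle} or a \emph{node} if their ratio is non-real, negative or positive irrational, respectively. Such a point has exactly two separatrices, which are smooth and transversal. Complex hyperbolic points and nodes are linearizable. A saddle is linearizable provided that the holonomy of one of its separatrices is \cite{MM80}.

An elementary point with a zero eigenvalue is a \emph{saddle-node}. In suitable coordinates the foliation near it is given by
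\begin{equation}\label{sn}
\dot z=z^{k+1},\qquad \dot w=w+zB(z,w),\qquad k\geqslant1.
\end{equation}
The holonomy of the \emph{strong separatrix} $\{z=0\}$ is \emph{parabolic}, i.e., tangent to the identity and different from it. There may be one more separatrix, called \emph{weak}; it is smooth and transversal to the strong one.

Points of these four types are called \emph{reduced}. Any other elementary non-dicritical point has the Poincar\'e--Dulac normal form
\begin{equation}\label{pd}
\dot z=z,\qquad \dot w=mw+z^m,\qquad m\geqslant1,
\end{equation}
and its only separatrix is $\{z=0\}$.

By Seidenberg's theorem, finitely many blow-ups make all singular points reduced. The exceptional divisor is a disjoint union of trees of smooth curves, and its intersection form is negative definite. If there are no dicritical points, then all these curves are invariant. We also need the Camacho--Sad formula. If a smooth compact invariant curve carries only non-degenerate singular points, then its self-intersection is the sum of their \emph{indices}, i.e., of the ratios of the transversal eigenvalue to the tangential one.

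\subsection{Minimal sets and invariant currents}

A \emph{minimal set} is a nonempty closed union of leaves in $\CP\smallsetminus\Sing\FF$ that is minimal with respect to inclusion. By the maximum principle, no nonempty closed union of leaves lies in the union of small balls around the singular points. So all such sets meet one compact subset of $\CP\smallsetminus\Sing\FF$, and by Zorn's lemma each of them includes a minimal set.

Each leaf of a minimal set $M$ is dense in $M$. If the trace of $M$ on a cross-section has an isolated point, then $M$ is a single properly embedded leaf. This leaf is algebraic by the theorems of Remmert--Stein and Chow.

Outside $\Sing\FF$, an invariant current is the integral of plaques against a locally finite transversal measure invariant under holonomy \cite{Su76}. An algebraic leaf defines an invariant current. For general facts on closed positive currents, including Siu's theorems, we refer to \cite[Chapter III]{Dem}.

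\subsection{Groups of germs}

A germ $h\colon(\CC,0)\to(\CC,0)$ is \emph{hyperbolic} if $|h'(0)|\ne1$. A parabolic germ $z+bz^{k+1}+\dots$, $b\neq0$, has \emph{order} $k$. The commutator of germs of orders $k$ and $l$ is either the identity or has order at least $k+l$; for $k\neq l$ its order is exactly $k+l$. Given a group $G$ of germs, we denote by $G_1$ its subgroup of germs with multiplier one.

\begin{lemma}\label{theta}
Let $G$ be finitely generated, and let $G_1$ be commutative. Then there is a nonzero formal meromorphic $1$-form $\theta$ such that $h^*\theta=c(h)\theta$, $c(h)\in\CC^*$, for all $h\in G$. If $G_1$ is trivial or $G$ has no hyperbolic elements, then we can achieve $|c(h)|=1$.
\end{lemma}

\begin{proof}
We use the formal classification of germs, see \cite[\S6]{IYa07}. If $G_1$ is trivial, then $G$ embeds into $\CC^*$. So it is either finite, or is commutative and contains a germ whose multiplier is not a root of unity. In both cases $G$ is formally linearizable, and we take $\theta=dz/z$ in the linearizing chart.

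Otherwise, write a parabolic element of $G$ as the time-one map of a formal vector field $\xi$. The germs tangent to the identity that commute with it belong to the flow of $\xi$. Since $G_1$ is normal, each $h\in G$ multiplies $\xi$ by a constant, and we take the form dual to $\xi$. The leading terms show that $c(h)$ is an integer power of $h'(0)$.
\end{proof}

\subsection{Integrating factors}

\begin{lemma}\label{darboux}
Suppose that $\FF$ has a Darboux integrating factor $R$.
\begin{itemize}
\item[(i)] $\FF$ has an algebraic leaf.
\item[(ii)] If the exponents of $R$ are real, then no infinite sequence of limit cycles has both properties a) and b). If $R$ is rational, then none has property a).
\item[(iii)] If all singular points are elementary and non-dicritical, then $\FF$ is given by a closed rational form.
\end{itemize}
\end{lemma}

\begin{proof}
Let $D\subset\CP$ be the union of the curves along which $R\omega$ vanishes, has a pole or ramifies. Near a generic point of such a curve $\{z=0\}$ we have $R\omega=z^a\omega'$, where $a\ne0$, and $\omega'$ is holomorphic and has no zeros. Then $a\,dz\wedge\omega'=-z\,d\omega'$, so $D$ is invariant. If $D$ were empty, $R\omega$ would be a nonzero holomorphic form on $\CP$. This proves (i).

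If the exponents are real, then $|R\omega|$ is a transversal metric outside $D$ invariant under holonomy. Hence all multipliers outside $D$ have modulus one. If $R$ is rational, then the local primitives of $R\omega$ differ by constants, and there are no limit cycles outside $D$. The homology of the finitely many leaves included in $D$ has finite rank, and (ii) follows.

In case (iii), the curve $D$ has only ordinary double points. The fundamental group of the complement to such a curve is commutative by the Fulton--Deligne theorem \cite{Del81}. Thus the monodromy of a primitive $H$ of $R\omega$ is a commutative group of affine maps. If it consists of translations, then $R$ is single-valued, hence rational. Otherwise it has a common fixed point, which we may assume to be zero. Then $H/R$ is single-valued. It is holomorphic outside an algebraic curve and has at most power growth near the smooth points of this curve, so it is rational. The required form is $dH/H=(R/H)\omega$.
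\end{proof}

A form $F\omega$ is closed if and only if $\eta=-dF/F$ satisfies
\begin{equation}\label{eta}
d\eta=0,\qquad d\omega=\eta\wedge\omega .
\end{equation}

\begin{lemma}\label{algebraic}
Let $\eta$ be a solution of \eqref{eta} with coefficients in a differential field extension of $\CC(x,y)$. Suppose that for each coefficient $A$ of $\eta$, the monomials of degree at most $m$ in $A,x,y$ span a space of dimension $O(m^2)$. Then either $\FF$ has a Darboux integrating factor with rational exponents, or
\begin{equation}\label{rational}
\eta=dS-\sum a_j\frac{dF_j}{F_j}
\end{equation}
with a rational function $S$ and distinct irreducible polynomials $F_j$. If $S$ is constant, then $\prod F_j^{a_j}$ is an integrating factor.
\end{lemma}

\begin{proof}
There are more than $m^3/6$ such monomials, hence $A$ is algebraic over $\CC(x,y)$. If $\eta$ is rational, then it has the form \eqref{rational}, as any closed rational form does. Otherwise $\eta$ has a Galois conjugate $\eta'\neq\eta$, which also satisfies \eqref{eta}. Then $\eta'-\eta=F\omega$ is closed, and $F\neq0$ is algebraic. All conjugates of $F$ are integrating factors, hence so is their geometric mean. The latter is a root of a rational function.
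\end{proof}

\section{Plan of the proof of Main Theorem}

As in \cite{GK15}, we first look for contracting holonomy maps, and then turn their periodic orbits into limit cycles. In our setting the first step may fail, and we show that in this case there is an integrating factor.

\subsection{Step 1: contracting maps}

By a \emph{holonomy map} we mean a univalent map $f$ between domains in cross-sections such that $z$ is joined to $f(z)$ by a leafwise path continuous in $z$.

\begin{definition}
Let $\Delta$ be a disc in a cross-section. Consider finitely many holonomy maps $f_j$ defined near $\overline\Delta$ such that $f_j(\overline\Delta)\subset\Delta$. Two such maps with disjoint images of $\overline\Delta$ form a \emph{horseshoe}. The maps $f_j$ form a \emph{covering family} if $\Delta^-\subset\bigcup f_j(\Delta^-)$ for some disc $\Delta^-\subset\Delta$.
\end{definition}

By the Schwarz lemma, compositions of the maps $f_j$ contract exponentially in their length. For a covering family, each point of $\Delta^-$ lies in the images of arbitrarily long compositions. So every nonempty open subset of $\Delta^-$ includes the image of $\overline\Delta$ under some composition, cf.\ \cite[Lemma 5]{GK15}. In particular, a covering family yields a horseshoe. Another source of horseshoes is the following observation, which is close to the construction of \cite{GK17}.

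\begin{lemma}\label{return}
Let $f$ be a holonomy map that fixes $p$, and let $h$ be a holonomy germ at $p$ with $h(p)\neq p$. If $f^N\to p$ uniformly near $h(p)$, then there is a horseshoe on any small disc around $p$.
\end{lemma}

\begin{proof}
For a small disc $\Delta\ni p$, the compact sets $f^N(h(\overline\Delta))$ avoid $p$ and tend to $p$. Take $f^N\circ h$ and $f^{N'}\circ h$ with $N'\gg N\gg1$.
\end{proof}

The next three lemmas are proved in Section~\ref{sec-maps}.

\begin{lemma}\label{minimal}
Let $M$ be a non-algebraic minimal set of an arbitrary foliation $\FF$. Then either $\overline M$ supports an invariant current, or $\FF$ has a horseshoe.
\end{lemma}

\begin{lemma}\label{germs}
Let $G$ be the holonomy group of a leaf.
\begin{itemize}
\item[(i)] If $G_1$ is not commutative, then there is a covering family on a disc in the cross-section whose closure avoids the base point.
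\item[(ii)] If $G$ contains a hyperbolic germ and a parabolic germ, then there is a horseshoe.
\end{itemize}
\end{lemma}

\begin{lemma}\label{chain}
Suppose that each minimal set is an algebraic leaf that includes the (punctured) weak separatrix of a saddle-node. Then there is a horseshoe.
\end{lemma}

The remaining cases are treated in Section~\ref{sec-factors}.

\begin{lemma}\label{curve}
Let $C$ be the closure of an algebraic leaf with holonomy group $G$. Suppose that the singular points of $\FF$ on $C$ are elementary and non-dicritical, and $C$ includes no weak separatrix. If $G_1$ is commutative, then $\FF$ has a Darboux integrating factor. If, in addition, $G_1$ is trivial or $G$ has no hyperbolic elements, then there is a factor with real exponents.
\end{lemma}

\begin{lemma}\label{current}
Suppose that $\FF$ has no dicritical points, and the closure of a non-algebraic minimal set supports an invariant current. Then $\FF$ has a Darboux integrating factor.
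\end{lemma}

\subsection{Step 2: limit cycles}

In \cite{GK15}, the maps $f_j$ have to satisfy a contraction assumption that involves all their heads and tails. In Section~\ref{sec-cycles} we show that no such assumption is needed.

\begin{lemma}\label{cycles}
A foliation with a horseshoe satisfies a)--c). If the infinite line is invariant, and there is a covering family with $\overline\Delta\subset\CC^2$, then the foliation satisfies a)--d).
\end{lemma}

These lemmas imply the theorem.

\begin{proof}[Proof of Main Theorem]
Under the assumptions of Item~1 or Item~2, there are no algebraic leaves, so there is a non-algebraic minimal set. Its closure supports no invariant current: for Item~2 this follows from Lemmas \ref{current} and \ref{darboux}(i). It remains to apply Lemmas \ref{minimal} and \ref{cycles}.

The first assertion of Item~3 follows from Lemma~\ref{darboux}(ii). For the second one, suppose that there are no horseshoes. If some minimal set is non-algebraic, then Lemmas \ref{minimal} and \ref{current} give a Darboux integrating factor. Otherwise, by Lemma~\ref{chain}, some algebraic leaf includes no weak separatrix. Its group $G_1$ is commutative by Lemma~\ref{germs}(i), so Lemma~\ref{curve} gives a Darboux integrating factor again. By Lemma~\ref{darboux}(iii), $\FF$ is given by a closed rational form.

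In Item~4, the ``only if'' part is Lemma~\ref{darboux}(ii). For the rest, apply Lemma~\ref{curve} to the infinite line. If there is no Darboux factor, then Lemma~\ref{germs}(i) applies. If there is no factor with real exponents, then one of the two parts of Lemma~\ref{germs} applies. Lemma~\ref{cycles} completes the proof.
\end{proof}

\subsection{Foliations of a given projective degree}

The following consequence answers a question from \cite[\S2.2]{GK17}.

\begin{corollary}
In the space of foliations of projective degree $d\geqslant2$, properties a)--c) hold on an open set whose complement lies in a countable union of proper complex algebraic subsets.
\end{corollary}

\begin{proof}
The paths that define a horseshoe fill a compact set of regular points, so having a horseshoe is an open condition. By the proof of Item~2, a foliation without horseshoes has a degenerate singular point, a singular point with a positive rational ratio of eigenvalues, or an invariant algebraic curve. For a fixed ratio and a fixed degree of the curve, these conditions are algebraic. Jouanolou's example \cite{J79} satisfies none of them.
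\end{proof}

\section{Construction of contracting maps}\label{sec-maps}

\subsection{Minimal sets without invariant currents}

Here we prove Lemma~\ref{minimal}. Suppose that $\overline M$ supports no invariant current. We use the Fubini--Study metric. Near each singular point we fix coordinates $(z,w)$ centered at this point, and put $\rho=|z|^2+|w|^2$.

\subsubsection{A flow that expands the leaves}

We start with Sullivan's duality argument \cite{Su76}; see \cite{FS08} for its version with singularities. Consider the positive $(1,1)$-currents of mass one, not necessarily closed, that are supported in $M\cup\Sing\FF$ and have zero product with the local defining forms of $\FF$. They form a weakly compact convex set. A closed positive current has no mass on points, so this set avoids the subspace of closed currents. By the Hahn--Banach theorem, some smooth real $2$-form is positive on this set and vanishes on closed currents. By de Rham's theorem, this form is exact; denote it by $d\beta$.

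Our convex set contains the Dirac currents of the tangent lines to the leaves in $M$, and of \emph{all} complex lines at the singular points. So $d\beta$ is positive on these lines.

Let us normalize $\beta$ near a singular point. After subtracting an exact form supported near this point, we have $|\beta|=O(\sqrt\rho)$. In a small ball, both $d\beta$ and $dd^c\rho$ are at least some $c>0$ on all complex lines. Take a function $\chi$ with values in $[0,1]$ that is supported in this ball, equals one near the center, and satisfies $|d\chi|\leqslant\delta/\sqrt\rho$. For any $\delta>0$, a slowly varying function of $\log\rho$ will do. Then
\[
d\bigl((1-\chi)\beta+\chi\,d^c\rho\bigr)=(1-\chi)\,d\beta+\chi\,dd^c\rho+d\chi\wedge(d^c\rho-\beta)
\]
is at least $c-O(\delta)>0$ on the complex lines in the ball. Thus we may assume that $\beta=d^c\rho$ in the balls $\{\rho<2\rho_0\}$.

The form $d\beta$ is an area form on the leaves in some open set $W$, $M\subset W\subset\CP\smallsetminus\Sing\FF$. Define a smooth real vector field $V$ on $W$, tangent to the leaves, by the leafwise equation $\iota_Vd\beta=\beta$. By Cartan's formula, its flow $\Phi_t$ multiplies the leafwise area by $e^t$.

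For $\rho<2\rho_0$, the field $V$ is a positive multiple of the leafwise gradient of $\rho$, so $\rho$ does not decrease along the orbits. Let $K$ be the complement to the balls $\{\rho<\rho_0\}$. We see that forward orbits cannot leave $K$. In particular, $\Phi_t$ is defined on the compact set $M\cap K$ for all $t\geqslant0$.

\subsubsection{Transversal derivatives}

Let $J_t(p)$ be the norm of the derivative of the holonomy along the orbit from $p$ to $\Phi_t(p)$. The product of $d\beta$ and the transversal area form is a volume form on $W$. The Jacobian of $\Phi_t$ with respect to it equals $e^tJ_t^2$.

Put $\eps=1/10$. We claim that
\begin{equation}\label{growth}
\max_{M\cap K}|\log J_N|\geqslant\eps N\quad\text{for infinitely many integers } N>0.
\end{equation}
Otherwise we can fix $N$ such that $e^{\eps N}\geqslant4$ and $|\log J_N|<\eps N$ on $M\cap K$. Put
\[
U_r=\{p\in K:\dist(p,M)<r\}.
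\]
For small $r_0$, we have $U_{r_0}\Subset W$, the map $\Phi_N\colon U_{r_0}\to K$ is defined, and $|\log J_N|<\eps N$ on $U_{r_0}$. For $p\in U_{r_0}$, the set $M$ meets the line through $p$ orthogonal to the leaf within the distance $2\dist(p,M)$ from $p$. Apply the holonomy along the orbit of $p$ to this point of $M$. If $r_0$ is small enough, we get
\[
\dist(\Phi_N(p),M)\leqslant4J_N(p)\dist(p,M)\leqslant e^{2\eps N}\dist(p,M).
\]
Hence for $r=r_0e^{-2\eps Nm}$, the map $\Phi_{Nm}$ embeds $U_r$ into $U_{r_0}$, and its Jacobian is at least $e^{(1-2\eps)Nm}$. The set $M$ includes a piece of a leaf in the interior of $K$, so the volume of $U_r$ is at least $\const\cdot r^2$. Therefore the volume of $U_{r_0}$ is at least $\const\cdot e^{(1-6\eps)Nm}$ for all $m$. This contradiction proves \eqref{growth}.

\subsubsection{A contracting return}

The rest is a standard use of the Pliss lemma, cf.\ \cite{HL14}. Take an orbit segment given by \eqref{growth}, and reverse it if $J_N>1$. We obtain points $p_0,\dots,p_N\in M\cap K$ joined by orbit segments of unit time. Let $a_j$ be the logarithm of the norm of the derivative of the holonomy from $p_j$ to $p_{j+1}$. These numbers are uniformly bounded, and $\sum a_j\leqslant-\eps N$. By the Pliss lemma \cite{Pl72}, there are at least $\const\cdot N$ indices $k$ such that
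\begin{equation}\label{pliss}
a_k+\dots+a_{l-1}\leqslant-\eps(l-k)/2\quad\text{for all } k<l\leqslant N.
\end{equation}

Let $\Delta_j$ be the disc of radius $\delta$ around $p_j$ in the line orthogonal to the leaf. By compactness, we can choose $\delta$ independent of $N$ so that the holonomy from $p_j$ to $p_{j+1}$ is defined on $\Delta_j$, and its derivative there is at most $e^{a_j+\eps/4}$. For $k$ as in \eqref{pliss}, induction on $l$ shows that the holonomy from $p_k$ to $p_l$ takes $\Delta_k$ into $\Delta_l$, with derivative at most $e^{-\eps(l-k)/4}$.

For large $N$, the pigeonhole principle gives two such indices $k<l$ with $l-k$ arbitrarily large and $\dist(p_k,p_l)$ arbitrarily small. Projecting back to $\Delta_k$ along the plaques, we get a holonomy map that takes $\Delta_k$ into a compact subset of itself. Its attracting fixed point $p$ is the limit of the orbit of $p_k$, so $p\in M$. Since $M$ is non-algebraic, $p$ is not isolated in $M\cap\Delta_k$. The leaf of $p$ is dense in $M$, so it meets $\Delta_k\smallsetminus\{p\}$. Lemma~\ref{return} yields a horseshoe.\qed

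\subsection{Holonomy group of a leaf}

The approximation of flows used below goes back to \cite{Il78,N94}; see also \cite[Lemma 7]{GK15}.

\begin{proof}[Proof of Lemma~\ref{germs}]
(i) Take non-commuting $g_1,h\in G_1$. Put $g_2=[g_1,h]$ and $g_{j+1}=[g_1,g_j]$ for $j=2,3,4$. The orders of these germs satisfy $k_1<\dots<k_5$.

Fix $j\leqslant4$. For all but finitely many directions $\alpha$, a small narrow sector around the ray $\arg z=\alpha$ lies in an attracting petal of $g=g_j$ or $g=g_j^{-1}$. Let $\zeta\sim\const\cdot z^{-k_j}$ be the Fatou coordinate in this petal. In this chart,
\[
g(\zeta)=\zeta+1,\qquad g_{j+1}(\zeta)=\zeta+c\,\zeta^{-\sigma}(1+o(1)),\qquad c\ne0,\quad\sigma=k_{j+1}/k_j-1>0.
\]
Hence for small real $t$, the holonomy maps $g^{-N}\circ g_{j+1}^{[tN^\sigma]}\circ g^N$ tend to $\zeta\mapsto\zeta+ct$ locally uniformly. This is the flow of a holomorphic vector field $\xi_j$. In the chart $s=\log z$, we have $\xi_j=c_je^{k_js}(1+o(1))\partial_s$ with $c_j\neq0$.

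By the Cauchy estimates, as $z\to0$ along the ray, the $1$-jet of $\xi_j$ is a positive multiple of $(w_j,k_jw_j)+o(1)$, where $w_j=c_je^{ik_j\alpha}$. The determinant with the rows $(w_j,k_jw_j,\bar w_j,k_j\bar w_j)$, $j=1,\dots,4$, is a trigonometric polynomial in $\alpha$. Its coefficient of the highest frequency $k_3+k_4-k_1-k_2$ equals
\[
\pm\,\bar c_1\bar c_2c_3c_4(k_2-k_1)(k_4-k_3)\neq0.
\]
So we can choose $\alpha$, and then a point $s_0$ on the ray, so that the $1$-jets of $\xi_1,\dots,\xi_4$ at $s_0$ form a real basis of $\CC^2$.

Apply the inverse function theorem to the $1$-jet at $s_0$ of the composition of the four flows. We see that for a fixed $\kappa<1$ close to one and any small $b\in\CC$, some uniform limit of holonomy maps has the form
\[
s_0+u\mapsto s_0+b+\kappa u+O(u^2),
\]
with the remainder uniform in $b$. Choose finitely many $b_j$, $|b_j|\leqslant1$, such that the open discs of radius $\kappa$ around them cover the closed unit disc. The maps $u\mapsto\kappa u+b_j$ form a covering family with $\Delta^-=\{|u|<1\}$ and $\Delta=\{|u|<2/(1-\kappa)\}$, and so do all holomorphic maps close to them. In the chart $(s-s_0)/r$ with small $r$, we have holonomy maps as close to them as we wish.

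(ii) We may assume that $G$ contains $f(z)=\mu z$, $|\mu|<1$, and $g(z)=z+bz^{k+1}+\dots$, $b\ne0$. Let $N\to\infty$ so that $\arg\mu^N\to0$. Since
\[
f^{-N}\circ g\circ f^N(z)=z+|\mu|^{Nk}\bigl(bz^{k+1}+o(1)\bigr),
\]
iterates of these maps approximate the real flow of $bz^{k+1}\partial_z$. Use the chart $\zeta=-1/(kbz^k)$ in a sector corresponding to the right half-plane. The flow becomes $\zeta\mapsto\zeta+t$. For a suitable $N$, the map $f^{-N}$ becomes $\zeta\mapsto a\zeta$ with $|a|<1/10$ and small $\arg a$. For large $r>0$, the maps $\zeta\mapsto a\zeta+r\pm r/4$ send the disc $|\zeta-r|\leqslant r/2$ to disjoint subsets of its interior. Holonomy maps close to them form a horseshoe.
\end{proof}

\begin{note}
Lemmas \ref{germs}(i) and \ref{cycles} give a)--d) for every $\FF\in\mathcal A_n'$ with unsolvable monodromy group at infinity, even if it has dicritical points there.
\end{note}

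\subsection{Chains of saddle-nodes}

\begin{proof}[Proof of Lemma~\ref{chain}]
First we describe the passage near a saddle-node \eqref{sn} with the weak separatrix $\{w=0\}$. Put $s=\log w$ and $Z=-1/(kz^k)$. In a small bidisc $|z|,|w|\leqslant\delta$, the leaves satisfy $|dZ/ds-1|<1/10$. Fix $z_0$ such that $Z_0=Z(z_0)$ is positive and large.

For $\Re\zeta<\log\delta$, consider the solution with $z=z_0$ at $s=\zeta$. Along the segments that start at $\zeta$ and lie in the strip $\Re\zeta\leqslant\Re s\leqslant\log\delta$, we have
\[
|Z-Z_0-(s-\zeta)|\leqslant\frac{|s-\zeta|}{10},\quad\text{hence}\quad |Z|\geqslant\frac{Z_0+|s-\zeta|}2,\quad|\arg Z|<\frac{3\pi}4 .
\]
So the solution is defined in the whole strip. It is injective there, because $\Re(dZ/ds)>0$. Let $D(\zeta)$ be the value of $z$ at $s=\log\delta$. Locally, $D$ is a holonomy map from $\{z=z_0\}$ to $\{w=\delta\}$, and
\begin{equation}\label{dulac}
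\log D(\zeta)=-\tfrac1k\log|\zeta|+O(1)\quad\text{as }\zeta\to\infty.
\end{equation}
The map $D$ is injective. Indeed, if $D(\zeta)=D(\zeta')$ and $\Re\zeta\leqslant\Re\zeta'$, then the first solution takes the value $z_0$ both at $\zeta$ and at $\zeta'$.

Letting $\Im\zeta\to\infty$ with $e^\zeta$ fixed, we see that a leaf through a point $(z_0,w)$, $0<|w|<\delta$, meets $\{w=\delta\}$ at points with arbitrarily small $z\neq0$. In other words, it accumulates to the strong separatrix.

Given a saddle-node, take the leaf that includes its strong separatrix. The closure of this leaf includes a minimal set, which includes the weak separatrix of some saddle-node. Repeating this, we find a cyclic sequence of saddle-nodes $p_1,\dots,p_r,p_{r+1}=p_1$, leaves $L_j$ and algebraic leaves $C_j\subset\overline{L_j}$ such that $L_j$ includes the strong separatrix of $p_j$, and $C_j$ includes the weak separatrix of $p_{j+1}$.

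Suppose that one of the leaves $L_j$, say $L_1$, is non-algebraic. It accumulates to $C_1$, hence to $L_2$, hence to $C_2$, and so on. Finally, it meets the cross-section $\{w=\delta\}$ of $p_1$ at a point with small $z\ne0$. This point lies in an attracting petal of the holonomy of the strong separatrix or of its inverse, and Lemma~\ref{return} applies.

Now suppose that $L_j=C_j$ for all $j$. Compose the map $D$ of $p_j$ with a holonomy along $C_j$ that ends on the cross-section $\{z=z_0\}$ of $p_{j+1}$, and take the logarithm. By \eqref{dulac}, we get a univalent map $g_j(\zeta)=-k_j^{-1}\log|\zeta|+O(1)$ defined for large $\zeta$ in a left half-plane. Put $c=1/(2\max k_j)$. For a large integer $N$, the maps $g_j+2\pi iN$ and $g_j+2\pi i(N+1)$ send the rectangle
\[
-2\log N\leqslant\Re\zeta\leqslant-c\log N,\qquad|\Im\zeta-2\pi N|\leqslant\log N
\]
into its interior. Let $f$ be the composition of the maps $g_j+2\pi iN$ along the cycle. It is univalent, and its fixed point $p$ attracts the whole rectangle. For large $m$, the map $h=f^m\circ(f+2\pi i)$ takes $p$ to a different point close to $p$. Near $p$, the function $\zeta$ is a chart on a cross-section, and $f$, $h$ are holonomy germs. Lemma~\ref{return} applies again.
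\end{proof}

\section{Construction of integrating factors}\label{sec-factors}

In both cases we solve \eqref{eta} along a compact invariant set. Then we verify the assumption of Lemma~\ref{algebraic} by a count of sections in the spirit of Siegel and Hartshorne \cite{H68}.

\subsection{Along an algebraic leaf}

The idea to spread an invariant form of a solvable holonomy group along the curve is classical, see \cite{CLS92,P99}.

\begin{proof}[Proof of Lemma~\ref{curve}]
All local branches of $C$ are smooth, so the normalization $\hat C\to\CP$ is an immersion. We extend it to a local biholomorphism from a surface that includes $\hat C$, and work on this surface. If $\hat C$ has genus $g$, then its normal bundle $\mathcal N$ has degree $3\deg C+2g-2>0$. In a chart where $\hat C=\{z=0\}$, a \emph{formal function} is a series $\sum a_k(w)z^k$ with coefficients holomorphic in a common disc.

Take the form $\theta$ from Lemma~\ref{theta}. Substituting local first integrals into $\theta$, we get closed formal meromorphic forms $F\omega$ near the regular points of $\hat C$. They are defined up to constant factors, so $\eta=-dF/F$ is single-valued. Let us extend $\eta$ to the singular points.

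Let $\lambda$ be the ratio of the transversal eigenvalue to the tangential one at such a point. There are formal functions $z,w$ that serve as coordinates, with $\hat C=\{z=0\}$, in which the foliation is given either by \eqref{pd} or by
\begin{equation}\label{nf}
\dot w=w,\qquad\dot z=z(\lambda+b).
\end{equation}
Here $b=0$ unless $\lambda=-p/q\leqslant0$ with coprime integers $p,q$. In the latter case, $b$ is a formal series in $u=z^qw^p$ with zero constant term.

For $\lambda\notin(-\infty,0]$, this is the Poincar\'e--Dulac theorem. For $\lambda\leqslant0$, rectify the formal separatrix transversal to $\hat C$, and divide the vector field by a unit to get $\dot w=w$, $\dot z=za(z,w)$. Then successive substitutions $z\mapsto z\exp(\psi_k(w)z^k)$, $k\geqslant0$, remove the non-resonant monomials $w^jz^k$ from $a$. All $\psi_k$ converge in the same disc, since for a fixed $k$ the denominators $j+k\lambda$ tend to infinity.

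The normal form is defined by the closed form
\[
\Omega=\frac{dz}z-\lambda\frac{dw}w,\qquad
\Omega=\frac{du}{qu\,b(u)}-\frac{dw}w,\qquad\text{or}\qquad
\Omega=d\Bigl(\frac w{z^m}\Bigr)-\frac{dz}z
\]
in the cases $b=0$, $b\neq0$ and \eqref{pd}, respectively. On a cross-section $\{w=w_0\}$, the local holonomy $h$ preserves $\Omega$. So the Laurent series $\psi=\theta/\Omega$ satisfies $\psi\circ h=c(h)\psi$. There are three possibilities.
\begin{itemize}
\item If $b\neq0$, or in case \eqref{pd}, some iterate of $h$ is parabolic. Then $\psi$ is constant.
\item If $b=0$ and $\lambda\notin\QQ$, then $h(z)=e^{2\pi i\lambda}z$, and $\psi=\const\cdot z^l$.
\item If $b=0$ and $\lambda\in\QQ$, then $\lambda=-p/q<0$, because the singular point is isolated and non-dicritical. Then $\psi$ is the product of $z^l$ and an invertible series in $z^q$.
\end{itemize}
In all cases, $\theta$ is the restriction of a closed form $(zw^{-\lambda})^l\psi_1\Omega$, where $\psi_1$ is an invertible formal first integral. This form equals $z^{l'}w^a\omega'$, where $l'$ is an integer, and $\omega'$ is a local defining form multiplied by a formal unit. Moreover, $e^{2\pi ia}=c(h)^{\pm1}$. Thus $\eta$ is a formal meromorphic form along the whole $\hat C$, and its poles are simple. Its residues are real provided that $|c|\equiv1$.

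The functions $x$, $y$ and the coefficients of $\eta$ are quotients, with a common denominator, of sections of a formal line bundle $\mathcal L$ defined by their poles. If a section of $\mathcal L^m$ vanishes to order $k$ along $\hat C$, then its leading term belongs to $H^0(\hat C,\mathcal L^m\otimes\mathcal N^{-k})$. This space has dimension $O(m)$, and is zero for $k>\const\cdot m$. So the sections of $\mathcal L^m$ form a space of dimension $O(m^2)$, and Lemma~\ref{algebraic} applies.

It remains to consider the case \eqref{rational}. Each curve in $\CP$ meets $C$. Hence all poles of $\eta$ are simple, and $S$ is constant. For the same reason, all $a_j$ are real if $|c|\equiv1$.
\end{proof}

\subsection{Along an invariant current}

Here we prove Lemma~\ref{current}. Let $M$ be the minimal set, and let $\pi\colon X\to\CP$ be the reduction of singularities. Pull the current back to $X$ and remove its components along the exceptional curves. We get an invariant current $T$ on $X$. By minimality, its support $\widetilde M$ is the closure of $M$ in $X$. Let $\nu$ be the corresponding transversal measure.

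Suppose that the Lelong numbers of $T$ are positive along a local curve. By Siu's theorems, $T$ dominates a multiple of a compact curve. This curve is invariant and non-exceptional, which is impossible since $M$ is non-algebraic. So there are no such local curves. In particular, $T$ has no mass on curves, and $\nu$ has no atoms.

We shall repeatedly use the following fact: \emph{if a hyperbolic or parabolic germ preserves $\nu$, then $\nu$ vanishes near its fixed point}. Indeed, any other point nearby has a neighborhood with infinitely many disjoint images in a compact set.

\subsubsection{Singular points in the support}

The cohomological part of the next lemma follows \cite{CLS88,Br99}. See also \cite{Re12} for a study of invariant currents near singular points.

\begin{lemma}\label{node}
All singular points in $\widetilde M$ are saddles or nodes. Both separatrices of such a saddle lie in $\widetilde M$. At some node, the Lelong number of $T$ is positive.
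\end{lemma}

\begin{proof}
Consider a saddle-node \eqref{sn}. Its strong separatrix has parabolic holonomy, so $\widetilde M$ avoids a set $\{|z|\leqslant\delta,\ |w|=r\}$. Thus a point of $\widetilde M$ with $0<|z|<\delta$, $|w|<r$ can be moved along its leaf over any path in the punctured disc, and stays in $\{|w|<r\}$. Move it to $\{z=z_0\}$, where $z_0^k<0$. For solutions of \eqref{sn} that start there, $z\to0$ in positive real time. For small $\delta$, the difference of two solutions staying in $\{|w|<r\}$ grows exponentially. So $\widetilde M$ has at most one point in this cross-section. Since $\nu$ has no atoms, it has none, and the saddle-node is not in $\widetilde M$.

Let $p$ be a saddle or a complex hyperbolic point. Near $p$, the foliation is generated by a field $v=z(\lambda_1+o(1))\partial_z+w(\lambda_2+o(1))\partial_w$. The set of $\tau\in\CC$ such that
\begin{equation}\label{tau}
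\Re\tau\lambda_1>0>\Re\tau\lambda_2
\end{equation}
is open and nonempty. Along the real flow of $\tau v$, $|z|$ grows and $|w|$ decays exponentially. If $p\in\widetilde M$, then points of $\widetilde M$ outside the axes accumulate to $p$. The flows of $\pm\tau v$ show that both axes lie in $\widetilde M$. Then their holonomies are not hyperbolic, so $p$ is a saddle.

Near any point of $X$, write $T=i\partial\bar\partial\varphi$ with a plurisubharmonic $\varphi$, and let $v$ be a local generator of the foliation. The invariance of $T$ means that $\iota_vT=0$, hence the distribution $g=v(\varphi)$ is a holomorphic function. The derivative of $\varphi$ along the real flow of $\tau v$ equals $2\Re\tau g$.

We claim that $g(p)=0$ at a saddle. Otherwise choose $\tau$ as in \eqref{tau} with $\Re\tau g(p)\neq0$. Changing the sign of $\tau$ and swapping the coordinates if needed, we have $\Re\tau g(p)>0$. The orbit of $(z,w)$ stays in a small bidisc for a time at least $c\log(1/|z|)-\const$, $c>0$. During this time $\varphi$ increases at a definite rate, and it is bounded from above. So $\varphi\leqslant c'\log|z|+\const$ with $c'>0$. Then the Lelong numbers are positive along $\{z=0\}$, a contradiction.

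Suppose that $g$ vanishes at all nodes in $\widetilde M$ as well. Outside $\widetilde M$ we take $\varphi=0$. At a non-degenerate singular point the components of $v$ generate the maximal ideal. So on each set of a fine cover of $X$ we have $v(\varphi_j)=\alpha_j(v)$ for a holomorphic $1$-form $\alpha_j$. The forms
\[
(\partial\varphi_j-\alpha_j)-(\partial\varphi_k-\alpha_k)
\]
are holomorphic and vanish on the leaves. Up to a constant factor, this cocycle represents the class $[T]\in H^1(X,\Omega^1_X)$. The exterior product of two such forms is zero, and so is their restriction to an invariant curve. Hence $[T]^2=0$, and $[T]\cdot E=0$ for each exceptional curve $E$. The second equality means that $[T]$ is the pullback of a nonzero class on $\CP$, which contradicts the first one.

So $g(p)\neq0$ at some node $p\in\widetilde M$. We may assume that the eigenvalues of $v$ at $p$ are positive. For $\Re\tau<0$, the orbits of $\tau v$ tend to $p$. As $\varphi$ is bounded from above, $\Re\tau g(p)\leqslant0$ for all such $\tau$, i.e., $g(p)>0$. Now the flow of $v$ gives $\varphi\leqslant c\log(|z|^2+|w|^2)+\const$ with $c>0$, as above.
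\end{proof}

\subsubsection{Symmetries of the measure}

For $p\in M$, let $\mathfrak g_p$ be the real Lie algebra of germs at $p$ of holomorphic vector fields on a cross-section whose real flows preserve $\nu$. If a nonzero $\xi\in\mathfrak g_p$ vanishes at $p$, then its time-one map is neither hyperbolic nor parabolic, so
\begin{equation}\label{center}
\xi'(p)\in i\RR\smallsetminus\{0\}.
\end{equation}
Thus $\dim\mathfrak g_p\leqslant3$. This dimension and the real rank of the evaluation map $\xi\mapsto\xi(p)$ are lower semicontinuous on $M$ and constant on the leaves. By minimality, both are constant on $M$, and the algebras $\mathfrak g_p$ form a local system.

Near a node $\dot w=w$, $\dot z=\lambda z$, the measure $\nu$ on $\{w=\const\}$ is invariant under an irrational rotation, hence under all rotations. So $iz\partial_z$ belongs to $\mathfrak g$ there. By Lemma~\ref{node}, the rank is not zero.

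Suppose that the rank equals two. Then $M$ is open, so $M=\CP\smallsetminus\Sing\FF$. This set is simply connected, hence $\mathfrak g$ has a nonzero global section $\xi$. The form $\omega/\omega(\xi)$ is closed and meromorphic outside a finite set. Thus it is rational, and Lemma~\ref{current} holds.

From now on, the rank equals one. No nonzero $\xi\in\mathfrak g_p$ vanishes at $p$: otherwise, by \eqref{center}, its bracket with a non-vanishing element would raise the rank to two. So $\mathfrak g_p=\RR\,\partial_t$ for a local chart $t$ on the cross-section. We regard $t$ as a local first integral, and call the first integrals $at+b$, $a\in\CC^*$, $b\in\CC$, \emph{admissible} at $p$. Continuation along the leaves preserves admissibility. Writing $dt=F\omega$, we obtain a well-defined germ $\eta=-dF/F$ of a meromorphic solution of \eqref{eta} along $M$.

\subsubsection{Extension to the closure}

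\begin{lemma}\label{extend}
The form $\eta$ extends to a meromorphic form with simple poles in a neighborhood of $\widetilde M$ in $X$.
\end{lemma}

\begin{proof}
It is enough to find, near each point of $\widetilde M$, a meromorphic form with simple poles whose germs coincide with $\eta$ at the points of $M$ outside a curve. Such points are dense in $\widetilde M$, so the germs along $\widetilde M$ will agree by the uniqueness theorem. Near a node, we use the admissible integral $\log(zw^{-\lambda})$.

Call a regular point $p\in\widetilde M$ \emph{tame} if there are a chart $z$ on a cross-section, $z(p)=0$, and $r>0$ such that $z^r$ is admissible at all points of $M$ close to $p$. Near a tame point, $z^r$ provides the required extension. The points of $M$ are tame with $r=1$, and tameness propagates along the leaves.

Consider a saddle in $\widetilde M$ with one tame separatrix. The holonomy $h$ of this separatrix preserves admissibility, and points of $M$ accumulate to its fixed point. So $h(z)^r=az^r+b$ near such a point, hence in a sector with vertex at zero. Then $b=0$, and $h$ is linear. Therefore the saddle is linearizable: $\dot w=w$, $\dot z=\lambda z$, $\lambda<0$, where $\{z=0\}$ is the tame separatrix.

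On a cross-section $\{w=w_0\}$, both the new coordinate $z$ and the tame chart linearize $h$. So the tame chart is $z\psi$, where $\psi$ is a constant for irrational $\lambda$, and an invertible function of $z^q$ if $\lambda$ has denominator $q$. In both cases $\psi$ extends to an invertible holomorphic first integral near the saddle. Every local leaf that passes close to the saddle, except for the axes, meets our cross-section near $z=0$. Hence
\[
t=(zw^{-\lambda}\psi)^r
\]
is admissible at the nearby points of $M$ outside the axes. It follows that the other separatrix is tame with exponent $-\lambda r$. Also, $dt$ is the product of powers of $z$ and $w$, a unit and a local defining form. So $\eta$ extends to the saddle with simple poles.

It remains to prove that the regular points of each exceptional curve $E\subset\widetilde M$ are tame. Let $E_1,\dots,E_s$ be the exceptional curves that can be reached from $E$ by passing through corners that are saddles. By Lemma~\ref{node}, they lie in $\widetilde M$ and carry only saddles and nodes. If one of these saddles has a non-exceptional separatrix, then this separatrix lies in $M$, and tameness propagates from it to $E$.

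Otherwise all these saddles are corners of the tree $\bigcup E_j$. Let $\lambda_{jk}<0$ be the index of $E_j$ at the corner $E_j\cap E_k$, so $\lambda_{jk}\lambda_{kj}=1$. Choose positive weights $m_j$ such that $m_k=-\lambda_{jk}m_j$ at each corner. By the Camacho--Sad formula,
\[
E_j\cdot\sum_km_kE_k=m_j\Bigl(E_j^2-\sum_k\lambda_{jk}\Bigr)\geqslant0,
\]
since the expression in parentheses is the sum of the indices at the nodes on $E_j$. This contradicts the negative definiteness of the intersection form.
\end{proof}

\subsubsection{Algebraicity}

Let $W$ be a connected neighborhood of $\widetilde M$ given by Lemma~\ref{extend}. The functions $x$, $y$ and the coefficients of $\eta$ are quotients, with a common denominator, of holomorphic sections of a line bundle $\mathcal L$ on $W$. Fix a Hermitian metric on $\mathcal L$ and a K\"ahler form $\varkappa$ on $X$. Let $p$ be the node from Lemma~\ref{node}, and let $\psi$ be a smooth function on $X\smallsetminus\{p\}$ equal to $\log(|z|^2+|w|^2)$ near $p$.

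Suppose that a nonzero section $s$ of $\mathcal L^m$ vanishes to order $k$ at $p$. Put
\[
\varphi_\delta=\log\bigl(|s|^2+\delta e^{k\psi}\bigr),\qquad
\chi_\delta=\frac{\delta e^{k\psi}}{|s|^2+\delta e^{k\psi}}.
\]
Near $\widetilde M$ and outside $p$, we have $i\partial\bar\partial\varphi_\delta\geqslant-C(m+k\chi_\delta)\varkappa$, where $C$ does not depend on $s$, $m$, $k$, $\delta$. Near $p$, we have $\varphi_\delta=k\psi+O(1)$. The Lelong number of $T$ at $p$ is positive. So by Demailly's comparison theorem \cite[Chapter III, \S7]{Dem}, the measure $i\partial\bar\partial\varphi_\delta\wedge T$ has an atom of mass $ck$ at $p$, with a fixed $c>0$. Its total mass is zero by the Stokes formula, hence
\[
ck\leqslant C\int(m+k\chi_\delta)\,\varkappa\wedge T .
\]
As $\delta\to0$, we have $\chi_\delta\to0$ outside the curve $\{s=0\}$, on which $T$ has no mass. Therefore $k\leqslant\const\cdot m$. Thus $\dim H^0(W,\mathcal L^m)=O(m^2)$, and Lemma~\ref{algebraic} applies.

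It remains to consider the case \eqref{rational}. The poles of $\eta$ in $W$ are simple, so $S$ is holomorphic in $W$. Then
\[
\int i\,dS\wedge d\bar S\wedge T=\int i\partial\bar\partial|S|^2\wedge T=0.
\]
Hence $S$ is constant on the leaves in $M$. These leaves are non-algebraic, so $S$ is constant. Lemma~\ref{current} is proved.\qed

\section{Construction of limit cycles}\label{sec-cycles}

Denote by $\mu(c)$ the multiplier of a leafwise loop $c$. We use the following test.

\begin{lemma}[{\cite[Lemma 9]{GK15}}]\label{test}
Simple pairwise disjoint limit cycles $c_j$ with $|\mu(c_1)|<1$ and $|\mu(c_j)|<|\mu(c_1)\cdots\mu(c_{j-1})|$ are homologically independent.
\end{lemma}

Suppose that $\FF$ has a horseshoe. First we put its paths on a graph. We may assume that $P\not\equiv0$. Let $\Theta$ be the union of the infinite line and the curve $\{P=0\}$. Outside $\Theta$, the function $x$ is a local coordinate on the leaves.

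The invariant components of $\Theta$ meet $\overline\Delta$ in a finite set, while the compositions of $f_1$ and $f_2$ have infinitely many fixed points. Choose such a fixed point whose leaf is not included in $\Theta$. One of the maps $f_1$, $f_2$ moves it, so Lemma~\ref{return} gives a horseshoe on an arbitrarily small disc around it. Let us slide this disc along the leaves. Thus we may assume that $\overline\Delta$ lies in a line $x=\const$, avoids $\Theta$, and meets no leaf included in $\Theta$.

For $z\in\overline\Delta$, the path from $z$ to $f_j(z)$ can be deformed in its leaf so that it avoids $\Theta$, and its projection to the $x$-axis is a polygonal line. Lifts of the same line serve all points close to $z$. By compactness, we can choose paths $\gamma_{j,z}$ from $z$ to $f_j(z)$ so that they have finitely many projections and lie in one compact set $K\subset\CC^2\smallsetminus\Theta$.

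The union of these projections is a finite plane graph. The leafwise lifts of its edges that lie in $K$ form an infinite graph $\Gamma$. By uniqueness of lifts, two edges of $\Gamma$ can meet only at a vertex, and each vertex lies on finitely many paths $\gamma_{j,z}$.

\begin{lemma}\label{simple}
For any finite set $Y$ of vertices and any $\eps>0$, the graph $\Gamma$ has a simple cycle $c$ that avoids $Y$ and satisfies $|\mu(c)|<\eps$.
\end{lemma}

We first explain why this is enough.

\begin{proof}[Proof of Lemma~\ref{cycles}]
Apply Lemma~\ref{simple} repeatedly, with $Y$ the set of vertices of $c_1,\dots,c_{j-1}$ and $\eps=|\mu(c_1)\cdots\mu(c_{j-1})|/j$. The resulting cycles $c_j$ have property a) by Lemma~\ref{test}. They have property b) by construction, and property c) since they lie in $K$.

Now suppose that the horseshoe comes from a covering family, and the infinite line is invariant. Let $U_j$ be a countable base of open subsets of the disc $\Delta^-$ of this family. Each $c_j$ is joined to the disc of the family by a leafwise path in a fixed bounded set. Some composition of the maps of the family takes the endpoint of this path to $U_j$, and the paths of all such compositions stay in a fixed bounded set as well. Attach to $c_j$ the resulting path to $U_j$, traversed forth and back. We obtain uniformly bounded representatives $\gamma_j$ of the same limit cycles, and $\gamma_j$ visits $U_j$. This is property d).
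\end{proof}

\begin{proof}[Proof of Lemma~\ref{simple}]
Let $\ell(c)$ be the number of edges of a path $c$. A periodic orbit $z_0,z_1,\dots,z_m=z_0$, $z_{k+1}=f_{j_k}(z_k)$, defines a closed path $c$ in $\Gamma$ composed of the paths $\gamma_{j_k,z_k}$. Its multiplier is exponentially small in $m$, and $\ell(c)\leqslant\const\cdot m$. So there is $\sigma>0$ such that all these paths satisfy
\begin{equation}\label{rate}
\log|\mu(c)|\leqslant-\sigma\ell(c).
\end{equation}

Fix $N$ with $e^{-\sigma N}<\eps$. There are only finitely many closed paths in $\Gamma$ that satisfy \eqref{rate} and have $1\leqslant\ell(c)\leqslant N$. Indeed, they have finitely many projections. For a given projection, their starting points form a compact set of hyperbolic, hence isolated, fixed points of the holonomy. Add the vertices of all these paths to $Y$.

Let $\Sigma$ be the finite set of points $z$ such that $\gamma_{1,z}$ or $\gamma_{2,z}$ meets $Y$. As in \cite[Lemma 10]{GK15}, some periodic orbit avoids $\Sigma$. Indeed, the $2^m$ compositions of length $m$ have disjoint images, hence distinct fixed points, and the orbits of at most $m|\Sigma|$ of them meet $\Sigma$.

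The corresponding closed path avoids $Y$. Cutting it at repeated vertices, we split it into simple cycles and edges traversed forth and back. Both sides of \eqref{rate} are additive, so one of the pieces satisfies \eqref{rate}. Its multiplier is not one, so this piece is a simple cycle. It avoids $Y$, hence it has more than $N$ edges, and the modulus of its multiplier is less than $\eps$.
\end{proof}

\end{document}
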